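\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Elliptic Cohomology of Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

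\begin{abstract}
We prove the analogue of Hodgkin's theorem for elliptic cohomology, with no primes inverted. For a compact, simple, simply-connected Lie group $G$ and a Landweber exact elliptic cohomology theory $E$, the ring $E^*(G)$ has a natural filtration whose associated graded ring is the homology of an explicit Koszul complex. The complex has one generator for each node of the affine Dynkin diagram, and its differential is given by theta constants. We also obtain an integral Borel presentation of $E^*(G/T)$. In Morava $E$-theory of height two, we show that the classifying space of the string group of $G$ has power series cohomology and satisfies an equivariant K\"unneth theorem.

\medskip\noindent
\emph{Key words:} elliptic cohomology; compact Lie groups; theta functions; string groups

\noindent
\emph{2020 Mathematics Subject Classification:} 55N34; 57T10; 14K25
\end{abstract}

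\section{Introduction}

Hodgkin \cite{Ho} showed that the $K$-theory of a compact simply-connected Lie group $G$ is an exterior algebra with one generator for each fundamental representation. Two further facts accompany this theorem: the representation ring $R(G)$ is polynomial, and equivariant $K$-theory satisfies a K\"unneth theorem over it \cite{Ho2}. The later computations in the subject all start from here. Seymour \cite{Se} treated $KR^*(G)$, Brylinski and Zhang \cite{BZ} treated the conjugation action, and Fok \cite{Fo} combined the two to find the rings $KR^*_G(G)$ and $KR^*(G)$. In each case the answer is uniform in $G$ and is read off from representation theory.

It is natural to ask for the corresponding starting point at the next chromatic height. There $K$-theory is replaced by elliptic cohomology, $KO$-theory by topological modular forms, and characters of $G$ by characters of its loop group, which are Weyl invariant theta functions \cite{KP}. This dictionary has been developed over $\mathbb{C}$ and over the Tate curve (cf.~\cite{An,Ga,Re}), but neither setting contains a point of height two. At such points the torsion in $H^*(G;\Z)$, which $K$-theory does not see, returns, and $E^*(G)$ need not be an exterior algebra. The available results are of two kinds. The Brown--Peterson cohomology of several exceptional groups and the Morava $K$-theory of the simple groups were computed case by case from ordinary cohomology \cite{Ya,HMNS,Ni}. The flag manifold has a Borel presentation in any oriented theory, but only after the torsion primes are inverted \cite{CPZ}.

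In this paper we give a uniform answer at all primes. Let $G$ be simple of rank $r$, and let $m_0,\dots,m_r$ be the comarks of its affine Dynkin diagram. The ring of invariant theta functions is polynomial on generators $\theta_i$ of level $m_i$. Let $c_i$ be the value of $\theta_i$ at the origin, which is the counterpart of the dimension of a fundamental representation. Our main result, Theorem~\ref{main}, says that for every Landweber exact elliptic cohomology theory $E$, locally on $\Spec E^0$,
\begin{gather*}
\gr E^*(G)\cong H_*\Big(E^0[t^{\pm1}]\otimes{\textstyle\bigwedge}(e_0,\dots,e_r),\ \ de_i=c_i\,(t^{m_i}-1)\Big).
\end{gather*}
The right-hand side is an exterior algebra of rank $2^r$ except at the supersingular curves whose characteristic divides some $m_i$. We also recover the two facts that accompany Hodgkin's theorem, provided that $G$ is replaced by its $3$-connected cover, the string group. In Morava $E$-theory of height two, the cohomology of its classifying space is the power series ring on the $\theta_i-c_i$ (Theorem~\ref{string}), and a K\"unneth theorem holds over this ring for all finite $G$-complexes (Theorem~\ref{kunneth}). In these two respects string groups play the part at height two that simply-connected groups play at height one.

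The main algebraic input is Looijenga's theorem \cite{Lo}, in the integral form proved by Davis \cite{Da}. The main topological input is the orientation of Ando, Hopkins and Strickland \cite{AHS}. A relation between string extensions of tori and Looijenga's line bundle was found in the complex analytic setting by Rezk \cite{Re}. The role of the degree four characteristic class also has a precedent for algebraic groups, where the second Morava $K$-theory detects the Rost invariant \cite{PS,LP}. At a supersingular point we determine the $E$-module spectrum of cochains on $G$, but we do not solve the extension problems of the filtration in closed form. Nor do we carry out the descent to topological modular forms.

Section~\ref{S2} collects what we need about theta functions, elliptic spectra and Koszul complexes. Section~\ref{S3} treats the flag manifold. Section~\ref{S4} proves the main results. Section~\ref{S5} contains the K\"unneth theorem, its consequences for homogeneous spaces and the conjugation action, and examples.

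Throughout, $G$ is compact, simple and simply-connected, with maximal torus $T$, Weyl group $W$ and weight lattice $\Lambda$. We write $q\in\operatorname{Sym}^2\Lambda=H^4(BT;\Z)$ for the invariant quadratic form with value $1$ on short coroots. It generates $H^4(BG;\Z)$. We put $m_0=1$, and $m_1,\dots,m_r$ are the coefficients of the coroot of the highest root in the basis of simple coroots. Their least common multiple $D$ is
\begin{center}
\begin{tabular}{c|ccccc}
type & $A_r$, $C_r$ & $B_r$ $(r\ge3)$, $D_r$ $(r\ge4)$, $G_2$ & $F_4$, $E_6$ & $E_7$ & $E_8$\\ \hline
$D$ & 1 & 2 & 6 & 12 & 60
\end{tabular}
\end{center}
and $D(p)$ is the largest power of $p$ dividing $D$. Cohomology is $\Z/2$-graded, $E^X$ is the spectrum of maps from $X_+$ to $E$, and $\Kos(Q;f)$ is the Koszul algebra of a sequence $f$ in a ring $Q$.

\section{Preliminaries}\label{S2}

\subsection{Theta functions}

Let $S=\Spec O$ be a nonempty affine open subscheme of the base of the universal smooth Weierstrass curve $C$. Thus $O$ is a domain which is smooth over $\Z$. Let $A=\Hom(\Lambda,C)$, so that each weight is a homomorphism $\lambda\colon A\to C$. To an element $V=\sum n_\lambda e^\lambda$ of the augmentation ideal $I\subset R(T)$ we attach the line bundle
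\begin{gather*}
L_V=\bigotimes\nolimits_\lambda\lambda^*\cO_C(0)^{\otimes n_\lambda}.
\end{gather*}
It is rigidified, i.e.\ trivialized along the zero section, because $\sum n_\lambda=0$. An isomorphism of rigidified line bundles on $A$ is unique if it exists. By the theorem of the cube, $L_V$ is trivial for $V\in I^3$. We identify $I^2/I^3$ with $\operatorname{Sym}^2\Lambda$ by $(1-e^\lambda)(1-e^\mu)\mapsto\lambda\mu$.

\begin{Definition}\label{defL}
Fix $V\in I^2$ representing $q$, and let $L=L_V$. This is an ample line bundle. Since $wV-V\in I^3$ for $w\in W$, it has a unique $W$-linearization preserving the rigidification.
\end{Definition}

\begin{Lemma}\label{good}\quad
\begin{enumerate}
\item[$1.$] There is a $W$-equivariant isomorphism $[n]^*L\cong L^{n^2}$ for every integer $n$.
\item[$2.$] The fixed scheme of a reflection $s_\alpha$ on $A$ is $\ker\alpha$, and $s_\alpha$ acts trivially on $L|_{\ker\alpha}$.
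\item[$3.$] A $W$-linearized line bundle with the same polarization as $L$ and with the property in $(2)$ differs from $L$ by a line bundle from $S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Both sides of (1) come from representatives of $n^2q$, and the rigidified isomorphism is equivariant by uniqueness.

We have $\lambda-s_\alpha\lambda=\langle\lambda,\alpha^\vee\rangle\alpha$, and $\langle\Lambda,\alpha^\vee\rangle=\Z$ because $G$ is simply-connected. This gives the fixed scheme. The reflection acts on $L|_{\ker\alpha}$ by a function equal to $1$ on the zero section. If $\alpha$ is primitive in $\Lambda$, then $\ker\alpha\cong C^{r-1}$ and the function is $1$. Otherwise $\alpha$ is a long root of type $C_r$ with $r\geq 1$. In that case $A=C^r$, the reflection is the inversion of one factor, and $L$ is pulled back from $(C/\pm1)^r$. This proves (2).

For (3), let $M$ be the quotient of the two bundles. It is algebraically trivial on each fibre. Pull it back along a simple coroot $C\to A$ and restrict to the generic fibre, which has characteristic $0$. The inversion acts trivially over $C[2]$, so the bundle descends to a bundle of degree $0$ on $\mathbb{P}^1$ and is trivial. The simple coroots identify $A$ with $C^r$, and the dual abelian scheme is separated. So $M$ comes from $S$, and $W$ acts on it through a character which is trivial on reflections.
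\end{proof}

Let $R=\bigoplus_{k\ge0}H^0(A,L^k)^W$. Over $\mathbb{C}$ the following result is due to Looijenga \cite{Lo} and Bernstein--Shvartsman \cite{BS}. Davis, extending work of Friedman and Morgan \cite{FM}, proved it for elliptic curves over any regular base, as a consequence of what he calls the Friedman--Morgan section theorem. His line bundle $\Theta_Y$ agrees with $L$ locally on $S$ by Lemma~\ref{good}(3).

\begin{Theorem}[\cite{Da}]\label{looijenga}
$\Spec R$ is an affine space bundle over $S$. Zariski locally on $S$, we have $R=O[\theta_0,\dots,\theta_r]$ with $\theta_i$ of degree $m_i$.
\end{Theorem}

From now on $S$ is small enough for such generators to exist, and we fix them. Let $\widetilde A=\Spec_A\bigoplus_{k\in\Z}L^k$, which is a $\mathbb{G}_m$-torsor over $A$. The rigidification is a $W$-fixed section $\widetilde0\colon S\to\widetilde A$. The $\theta_i$ are functions on $\widetilde A$, and we call $c_i=\theta_i(\widetilde0)\in O$ the \emph{theta constants}.

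\begin{Corollary}\label{flat}
The map $\pi=(\theta_0,\dots,\theta_r)\colon\widetilde A\to\mathbb{A}^{r+1}_S\setminus0$ is finite and flat of degree $|W|$. Its geometric fibres are the $W$-orbits. In particular, $\pi^{-1}(c)$ is a nilpotent thickening of the section $\widetilde0$.
\end{Corollary}

\begin{proof}
As $L$ is ample, $\widetilde A$ is the complement of the vertex in $\Spec\bigoplus_{k\ge0}H^0(A,L^k)$. So $\pi$ is the quotient map for the faithful action of $W$. A finite surjection between regular integral schemes is flat.
\end{proof}

Let $x$ be the standard coordinate on $C$ near the origin and put $x_\lambda=\lambda^*x$. The completion of $A$ along the zero section has ring of functions $B=O[[x_1,\dots,x_r]]$, where the $x_j$ belong to the fundamental weights. Fix a trivialization $s$ of $L$ near the zero section which extends the rigidification. We write $t$ for $s$ regarded as a function on $\widetilde A$. Then
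\begin{gather*}
\theta_i=t^{m_i}\vartheta_i,\qquad\text{where }\ \vartheta_i\in B\ \text{ and }\ \vartheta_i(0)=c_i.
\end{gather*}
We shall use the notation
\begin{gather*}
z_i=\theta_i-c_i,\qquad f_i=z_i|_{x=0}=c_i(t^{m_i}-1),\qquad 0\le i\le r.
\end{gather*}

\subsection{Elliptic spectra}

An \emph{elliptic spectrum} is a homotopy commutative, even periodic ring spectrum $E$, together with an elliptic curve over $E^0$ and an isomorphism of its formal group with that of $E$ \cite{AHS}. We always assume that the curve is pulled back along a chosen homomorphism $O\to E^0$, with $O$ as above. This can be arranged Zariski locally on $\Spec E^0$, and we keep the same notation after base change. Thus $E^0(BT)=E^0[[x_1,\dots,x_r]]$, and $x_\lambda$ is the Euler class of $e^\lambda$. For $V\in I$, the Thom module $E^0(BT^{-V})$ consists of the formal sections of $L_V$.

\begin{Theorem}[\cite{AHS}]\label{sigma}
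Virtual complex bundles $\xi$ with a $BU\langle6\rangle$-structure have natural multiplicative Thom classes $\sigma(\xi)$ in $E$-theory. For $\xi=(1-L_1)(1-L_2)(1-L_3)$ on $(\mathbb{CP}^\infty)^3$, this class is the restriction of the trivialization given by the theorem of the cube.
\end{Theorem}

Two $BU\langle6\rangle$-structures on a bundle over a space $X$ with $H^1(X;\Z)=0$ differ by a class $\kappa\in H^3(X;\Z)$. The Thom classes then differ by the factor $\kappa^*t_0$, for a universal group-like unit $t_0\in E^0(K(\Z,3))$.

By a \emph{supersingular theory} we mean the Morava $E$-theory of the universal deformation of a supersingular curve over $k=\overline{\mathbb{F}}_p$. It is a Landweber exact elliptic spectrum and an $E_\infty$-ring \cite{GH}. Its coefficient ring is $E^0=\mathbb{W}(k)[[v]]$, with maximal ideal $\fm$. By Ravenel and Wilson \cite{RW} (see \cite{JW} for $p=2$, and \cite{HS} for the passage to $E$-theory), $E^*(K(\Z,3))$ is then a power series ring in one even variable. Modulo $\fm$ it defines a formal group of height one. The next lemma is essentially due to Ando and Strickland \cite{ASt}.

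\begin{Lemma}\label{weil}
For a supersingular theory, $E^0(K(\Z,3))=E^0[[t_0-1]]$.
\end{Lemma}

\begin{proof}
Modulo $\fm$, the class $t_0$ is a homomorphism from a formal group of dimension one and height one to $\widehat{\mathbb{G}}_m$. Suppose that it is not an isomorphism. Then it factors through Frobenius, so it is trivial on the kernel of $p$. Hence $\kappa^*t_0\equiv1\bmod\fm$ whenever $p\kappa=0$. This applies to every $\kappa\in H^3(X;\Z)$ for $X=B\Z/p\times B\Z/p$.

The Thom module of $\xi=(1-L_1)(1-L_2)$ is the Poincar\'e bundle $\mathcal{P}$, up to inversion. The virtual representation $p\xi$ is congruent modulo the cube of the augmentation ideal to both $(1-L_1^p)(1-L_2)$ and $(1-L_1)(1-L_2^p)$, and these vanish on $X$. So $p\xi$ has two $BU\langle6\rangle$-structures on $X$. By Theorem~\ref{sigma}, their Thom classes are the trivializations of $\mathcal{P}^p$ on $C[p]\times C[p]$ coming from $\mathcal{P}^p\cong(p\times1)^*\mathcal{P}$ and $\mathcal{P}^p\cong(1\times p)^*\mathcal{P}$. Their ratio is the Weil pairing. Since $C[p]\times C[p]=\Spec E^0(X)$ and the Weil pairing over $k$ is perfect, the ratio is not $1$ modulo $\fm$. This is a contradiction.
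\end{proof}

\begin{Lemma}\label{LH}
Let $E$ be a supersingular theory and $Z\to X\to Y$ a fibration of connected spaces. Suppose that $y_1,\dots,y_n\in\widetilde E^0(X)$ and that $E^*(Z)=E^*[[y_1,\dots,y_n]]$. Then $E^*(X)=E^*(Y)[[y_1,\dots,y_n]]$.
\end{Lemma}

\begin{proof}
Finitely generated $E^0$-modules are linearly compact, so the $E$-cohomology of a space is the inverse limit over its finite subcomplexes. The $y_i$ are nilpotent on each of these. Hence there is a map $E^*(Y')[[y]]\to E^*(X\times_YY')$ of additive cohomology theories on spaces $Y'$ over $Y$. It is an isomorphism for points, and therefore for all $Y'$.
\end{proof}

\subsection{Koszul objects}

Let $\cA$ be an even periodic $E_\infty$-ring. A \emph{filtered module} is a sequence $\cdots\to X_{n-1}\to X_n\to\cdots$ of $\cA$-modules, and $\gr_nX$ is the cofibre of $X_{n-1}\to X_n$. Filtered modules have the usual convolution tensor product. We regard an ordinary module as a filtered module which is zero for $n<0$ and constant for $n\ge0$. The unit $\one$ arises in this way from $\cA$. Put $X(1)_n=X_{n-1}$, and let $\tau\colon X(1)\to X$ be the structure map.

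\begin{Definition}
For $g\in\pi_0\cA$, let $X/g$ be the cofibre of $g\tau\colon X(1)\to X$. For a sequence $g=(g_1,\dots,g_l)$, let $K_\cA(g)=\bigotimes_i\one/g_i$. Its colimit is the iterated cofibre $\cA/(g_1,\dots,g_l)$.
\end{Definition}

The first page of the spectral sequence of $K_\cA(g)$ is $\Kos(\pi_*\cA;g)$. For any finite filtration, an element of $\pi_*\gr_nX$ is a permanent cycle if and only if it lifts to $\pi_*X_n$. We say that $X$ \emph{collapses} if every $d_1$-cycle is a permanent cycle.

\section{The flag manifold $G/T$}\label{S3}

\begin{Theorem}\label{borel}
For every elliptic spectrum $E$, there is an isomorphism of rings
\begin{gather*}
E^0(G/T)\cong E^0\otimes_O\cO\big(\pi^{-1}(c)\big)=E^0[[x_1,\dots,x_r]][t^{\pm1}]\big/\big(t^{m_i}\vartheta_i-c_i,\ 0\le i\le r\big).
\end{gather*}
Here $x_\lambda$ is the Euler class of the line bundle of weight $\lambda$. The unit $t$ is the image of the Borel equivariant class in $E^0_T(G/T)$ whose value at the fixed point $w$ is $w(s)/s$.
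\end{Theorem}

\begin{proof}
As $G/T$ has only even cells, its cohomology is obtained from its complex cobordism by base change. So we may take $E$ to be the Landweber exact theory with $E^0=O$. The locus $t=1$ defines a map $\Spec B\to\widetilde A$. Put
\begin{gather*}
Y=\Spec B\times_{\mathbb{A}^{r+1}_S}\widetilde A,\qquad
\Gamma=\Big\{(b_w)\in\prod\nolimits_WB\ :\ b_w\equiv b_{s_\alpha w}\bmod x_\alpha\ \text{ for all }w,\alpha\Big\}.
\end{gather*}
We shall embed both $E^0_T(G/T)$ and $\cO(Y)$ in $\Gamma$, and show that both agree with $\Gamma$ at every prime $\fp\subset B$ of height one. Both are finitely generated projective modules over the regular domain $B$, so they are then equal.

If $\lambda$ and $\mu$ are linearly independent, then $(\lambda,\mu)\colon A\to C^2$ is flat, so $x_\lambda$ and $x_\mu$ do not both lie in $\fp$. In particular, at most one positive root $\alpha$ has $x_\alpha\in\fp$. If there is none, then $\Gamma_\fp=\prod_WB_\fp$. Otherwise $\Gamma_\fp$ is the product, over the pairs $\{w,s_\alpha w\}$, of the rings $\{(b,b'):b\equiv b'\bmod x_\alpha\}$.

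The argument for $E^0_T(G/T)$ is standard (cf.~\cite{HHH}). Restriction to the fixed points lands in $\Gamma$, because $w$ and $s_\alpha w$ lie on an invariant $2$-sphere of weight $\pm\alpha$. In a basis adapted to the Bruhat cells this restriction is triangular, with the Euler classes of the cells on the diagonal. Its determinant is therefore a unit multiple of $\prod_{\alpha>0}x_\alpha^{|W|/2}$. Comparing lengths gives $E^0_T(G/T)_\fp=\Gamma_\fp$.

By Corollary~\ref{flat}, $Y$ is finite and flat of degree $|W|$ over $B$. It has sections $\varepsilon_w(b)=(b,w^{-1}b)$, which are distinct at the generic point. They define an injection $\cO(Y)\to\prod_WB$. Suppose that $\varepsilon_w$ and $\varepsilon_{w'}$ meet over $\fp$, where $w\ne w'$, and put $\gamma=w'w^{-1}$. Then $x_{\gamma\lambda-\lambda}\in\fp$ for every $\lambda$. So $\gamma-1$ has rank one, and $\gamma$ is a reflection $s_\alpha$. By Lemma~\ref{good}(2), the subscheme on which $\varepsilon_w$ and $\varepsilon_{s_\alpha w}$ agree is exactly $\{x_\alpha=0\}$. Hence $\cO(Y)\subset\Gamma$, and $\cO(Y)_\fp$ is a product of factors of rank one or two, indexed like those of $\Gamma_\fp$. A subalgebra of $B_\fp\times B_\fp$ is determined by the subscheme on which its two projections agree. So $\cO(Y)_\fp=\Gamma_\fp$.

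Thus $E_T^0(G/T)=\cO(Y)$. The functions $x_\lambda$ and $t$ on the second factor of $Y$ take the values $x_{w\lambda}$ and $w(s)/s$ on $\varepsilon_w$, and the former are the values of the Euler class. Now apply $-\otimes_BO$.
\end{proof}

Let $O\to k$ be a homomorphism to an algebraically closed field, and put
\begin{gather*}
d=\gcd\{m_i:\ c_i\ne0\text{ in }k\}.
\end{gather*}
The set is nonempty by Corollary~\ref{flat}, and the $f_i$ generate the ideal $(t^d-1)$ of $k[t^{\pm1}]$. Thus $d$ measures the failure of the Euler classes to generate the cohomology of $G/T$.

\begin{Proposition}\label{constants}
If $C_k$ is supersingular of characteristic $p$, then $d=D(p)$. In all other cases $d=1$.
\end{Proposition}

\begin{proof}
The scheme $\mu_d$ lies in $\pi^{-1}(c)_k$, which has a single point. So $d=1$ in characteristic $0$, and $d$ is a power of $p$ in characteristic $p$. Since $d$ divides some $m_i$, it divides $D(p)$.

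If $C_k$ is ordinary, its formal group is isomorphic to $\widehat{\mathbb{G}}_m$. The ring of Theorem~\ref{borel}, tensored with $k$, is then $K^0(G/T)\otimes k$, which is generated by line bundles \cite{Pi}. Its quotient by the Euler classes is $k[t]/(t^d-1)$, so $d=1$.

Let $C_k$ be supersingular, and lift $O\to k$ to $\mathbb{W}(k)$. We work over an algebraic closure of the fraction field of $\mathbb{W}(k)$. Choose $i$ with $D(p)\mid m_i$, and a point $\widetilde a\in\widetilde A$ at which $\theta_j=0$ for all $j\ne i$. Let $\zeta$ be a root of unity of order $D(p)$. Then $\pi(\zeta\widetilde a)=\pi(\widetilde a)$, so $\zeta\widetilde a=w\widetilde a$ for some $w\in W$.

For a point $a$ of the fixed subgroup $A^w$, let $\chi(a)$ be the scalar by which $w$ acts on the fibre of $L$ at $a$. The function $\chi$ is locally constant, and we have found a value of order $D(p)$. Each component of $A^w$ contains a torsion point, and $\chi(na)=\chi(a)^{n^2}$ by Lemma~\ref{good}(1). Taking a suitable $n$ prime to $p$, we obtain a point $a\in A^w$ of $p$-power order with $\chi(a)$ of order $D(p)$. Every invariant section whose level is not divisible by $D(p)$ vanishes at $a$. As $C_k$ is supersingular, $a$ specializes to the origin. Hence $c_j=0$ in $k$ whenever $D(p)\nmid m_j$, which means that $D(p)\mid d$.
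\end{proof}

\section{Elliptic cohomology of compact simply-connected Lie groups}\label{S4}

Put $\cK=\Kos(E^0[t^{\pm1}];f_0,\dots,f_r)$. The proof of the main theorem has four steps.
\begin{enumerate}
\item We use the bundle $G\to G/T$ to construct a spectral sequence from $H_*(\cK)$ to $E^*(G)$.
\item For a supersingular theory we realize $t$ on the classifying space of the string cover of $T$. This identifies the spectral sequence with that of a Koszul object over $E^{K(\Z,3)}$.
\item We show that this Koszul object collapses.
\item We pass from supersingular theories to all Landweber exact ones.
\end{enumerate}

\subsection{A spectral sequence}

The group $G$ is the fibre product over $G/T$ of the circle bundles of the line bundles $L_1,\dots,L_r$ of the fundamental weights. Let $\mathbb{S}$ be the sphere spectrum. At a point $y\in G/T$, filter the ring $\mathbb{S}^{S(L_j)_y}$ by placing $\mathbb{S}$ in filtration $0$ and the whole ring in filtration $1$. Take the tensor product over $j$, and then sections over $G/T$. The result is a filtered ring spectrum $F$, made of finite spectra, with $F_r=\mathbb{S}^G$. Its graded piece $\gr_nF$ is the $n$-fold suspension of the sum of the duals of the Thom spaces of $\bigoplus_{j\in J}L_j$, where $|J|=n$. We filter $E^*(G)$ by means of $E\otimes F$.

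\begin{Proposition}\label{ss}
For every elliptic spectrum $E$, the spectral sequence of $E\otimes F$ is multiplicative and converges to $E^*(G)$. Its second page is $H_*(\cK)$.
\end{Proposition}

\begin{proof}
By the Thom isomorphism, the first page is $\Kos(E^0(G/T);x_1,\dots,x_r)$. The sequence $x$ is regular in $B[t^{\pm1}]$. So is $z$, because $\pi$ and the map $\Spec B[t^{\pm1}]\to\widetilde A$ are flat. We obtain quasi-isomorphisms of differential graded algebras
\begin{gather*}
\Kos\big(B[t^{\pm1}]/(z);x\big)\longleftarrow\Kos\big(B[t^{\pm1}];x,z\big)\longrightarrow\Kos\big(O[t^{\pm1}];f\big).
\end{gather*}
These are bounded complexes of flat $O$-modules, so we may tensor with $E^0$. Now use Theorem~\ref{borel}.
\end{proof}

\subsection{The classifying space of the string group}

In this subsection and the next, $E$ is a supersingular theory. For a closed subgroup $H\subset G$, let $\BB H$ be the homotopy fibre of $q\colon BH\to K(\Z,4)$. Thus $\BB G$ is the classifying space of the string group of $G$. There are fibrations
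\begin{gather*}
K(\Z,3)\to\BB T\to BT,\qquad G/T\to\BB T\to\BB G,
\end{gather*}
and $W$ acts on $\BB T$ over $\BB G$.

\begin{Proposition}\label{torus}
$E^*(\BB T)$ is even, and is $W$-equivariantly isomorphic to the completion $E^0[[x_1,\dots,x_r,t-1]]$ of $\widetilde A$ along $\widetilde0$. Restriction to $K(\Z,3)$ is the quotient map by $(x_1,\dots,x_r)$. Restriction to $G/T$ is the quotient map by $(z_0,\dots,z_r)$.
\end{Proposition}

\begin{proof}
Let $V$ be as in Definition~\ref{defL}. Then $c_1(-V)=0$ and $c_2(-V)=q$, so $\BB T$ is the pullback of $BU\langle6\rangle\to BSU$ along $-V$. Hence $\sigma(-V)$ trivializes $L$ over $E^0(\BB T)$. Define $t\in E^0(\BB T)$ by $s=t\,\sigma(-V)$. It restricts to $t_0^{\pm1}$ on $K(\Z,3)$. Lemmas~\ref{weil} and~\ref{LH} now give the ring structure and the first restriction map.

Since $H^1(\BB T;\Z)=H^3(\BB T;\Z)=0$, a bundle on $\BB T$ has at most one $BU\langle6\rangle$-structure. Therefore
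\begin{gather*}
w\,\sigma(-V)=\sigma(-wV)=\sigma(-V)\,\sigma(V-wV).
\end{gather*}
The element $V-wV\in I^3$ is an integral combination of products $(1-e^\lambda)(1-e^\mu)(1-e^\nu)$. By Theorem~\ref{sigma}, the last factor is the rigidified trivialization that defines the linearization of $L$. So $\sigma(-V)$ is an invariant section of $L$, and $w(t)=(w(s)/s)\,t$. This is the action of $W$ on $\widetilde A$.

The first projection of $\BB T\times_{\BB G}\BB T$ is pulled back from the $G/T$-bundle over $BT$. So its total space has cohomology $E^0(\BB T)\otimes_{E^0(BT)}E^0_T(G/T)$, which embeds in $\prod_WE^0(\BB T)$. Under this embedding the second projection sends $t$ to $(w(t))_w=t\cdot(w(s)/s)_w$. Restricting to a point of the first factor, we see that $t|_{G/T}$ is the class $t$ of Theorem~\ref{borel}. This gives the second restriction map.
\end{proof}

\begin{Theorem}\label{string}
For a supersingular theory at any prime, $E^*(\BB G)$ is even and
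\begin{gather*}
E^0(\BB G)=E^0(\BB T)^W=E^0[[\theta_0-c_0,\dots,\theta_r-c_r]].
\end{gather*}
The ring $E^0(\BB T)$ is free of rank $|W|$ over it, on classes which restrict to a basis of $E^0(G/T)$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{torus}, there are classes $b_w\in E^0(\BB T)$ with $b_1=1$ which restrict to a basis of $E^0(G/T)$. By the Leray--Hirsch theorem they are a basis of $E^*(\BB T)$ over $E^*(\BB G)$. So $E^*(\BB G)$ is even and is contained in the invariants.

By Corollary~\ref{flat}, the domain $E^0(\BB T)$ is also free of rank $|W|$ over the normal domain $E^0[[z]]$. As $W$ acts faithfully, Galois theory shows that $E^0[[z]]$ is the ring of invariants. The $b_w$ generate $E^0(\BB T)$ over $E^0[[z]]$, so they are a basis over this ring as well. Write an invariant $y$ as $\sum y_wb_w$ with $y_w\in E^0(\BB G)$. Comparing with $y=y\,b_1$ gives $y=y_1$.
\end{proof}

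From now on $\cA=E^{K(\Z,3)}$, so that $\pi_0\cA=E^0[[t-1]]$.

\begin{Corollary}\label{zigzag}
$E\otimes F$ and $K_\cA(f_0,\dots,f_r)$ are joined by maps of filtered $E$-modules which are isomorphisms on the second page.
\end{Corollary}

\begin{proof}
The Thom classes of the $L_j$ identify $E\otimes F$ with $K_{E^{G/T}}(x)$. Let $\cD=E^{\BB T}$. The $z_i$ vanish on $G/T$, so the unit of $E^{G/T}$ extends over each $\one/z_i$. Multiplying these extensions gives a map $K_\cD(z)\to E^{G/T}$. Similarly there is a map $K_\cD(x)\to\cA$. On the first page they are the Koszul resolutions of the two regular quotients in Proposition~\ref{torus}. The required maps are
\begin{gather*}
K_{E^{G/T}}(x)\longleftarrow K_\cD(x)\otimes K_\cD(z)\longrightarrow K_\cA(f).\qedhere
\end{gather*}
\end{proof}

\subsection{Collapse of the spectral sequence}

In general $H_*(\cK)$ is not generated in degrees $0$ and $1$, so multiplicativity alone does not give the collapse. We shall also use that every $f_i$ is divisible by $t-1$.

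\begin{Lemma}\label{regular}
Let $\Phi\in\pi_0\cA$ be such that $Q=\pi_0\cA/(\Phi)$ is a regular local ring of dimension two. Then $K_\cA(h)\otimes\cA/(\Phi)$ collapses for every sequence $h$.
\end{Lemma}

\begin{proof}
Each filtered module $\one/h_i$ has a pairing with a two-sided unit. This is clear if $h_i=0$. Otherwise the obstruction to extending the fold map over the top cell of $\one/h_i\otimes\one/h_i$ lies in $\pi_1(\cA/(h_i))$, which is zero because $\pi_0\cA$ is a domain. The same holds for $\cA/(\Phi)$. The tensor product of these pairings induces the exterior product on the first page $\Kos(Q;h)$. So the permanent cycles form a $Q$-subalgebra. It contains the module $Z_1$ of $1$-cycles.

It remains to show that the module $Z_n$ of $n$-cycles is $\bigwedge^nZ_1$. This is clear if $h$ is zero in $Q$. Otherwise we divide $h$ by its greatest common divisor in $Q$, which does not change the cycles. Then $h$ is unimodular at all primes of height at most one, and $\bigwedge^nZ_1\to Z_n$ is an isomorphism at those primes. Both modules are free, because $Q$ has global dimension two. So the map is an isomorphism.
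\end{proof}

\begin{Lemma}\label{rescale}
Let $u\in\pi_0\cA$ be nonzero. Suppose that $uy$ is a permanent cycle for every $d_1$-cycle $y$ of $K_\cA(g_0,\dots,g_r)$. Then $K_\cA(ug_0,\dots,ug_r)$ collapses.
\end{Lemma}

\begin{proof}
Let $U$ be the filtered module $\cdots\to\cA\xrightarrow{u}\cA\xrightarrow{u}\cdots$. For a filtered module $Y$, let $Y^u$ be the termwise tensor product of $Y$ and $U$. It has the same terms as $Y$, and its structure maps are multiplied by $u$. Multiplication by $u$ on $Y_{n-1}$ and the identity of $Y_n$ induce a natural transformation of exact functors $\gr_n(Y^u)\to\gr_nY$.

Since $\pi_1\cA=0$, a self-map of $U$ is determined up to homotopy by its components. So $\tau\colon U(1)\to U$ is multiplication by $u$ under the evident identification $U(1)=U$. It follows that $Y^u(1)=Y(1)^u$ and $\tau_{Y^u}\simeq(u\tau_Y)^u$. Taking cofibres gives
\begin{gather*}
Y^u/g\simeq(Y/ug)^u.
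\end{gather*}

Call a map $\rho\colon X\to Y^u$ \emph{admissible} if each composite $\varphi_n\colon\gr_nX\to\gr_n(Y^u)\to\gr_nY$ is an equivalence. The map $\one\to\one^u$ which is the identity in filtration $0$ is admissible. If $\rho$ is admissible, then so is the induced map $X/g\to Y^u/g\simeq(Y/ug)^u$, by the five lemma. By induction we obtain an admissible map for $X=K_\cA(g)$ and $Y=K_\cA(ug)$.

The maps $(u\rho_{n-1},\rho_n,\varphi_n)$ form a map from the cofibre sequence $X_{n-1}\to X_n\to\gr_nX$ to the one for $Y$. So the connecting homomorphisms satisfy
\begin{gather*}
\partial\varphi_n(y)=\rho_{n-1}\partial(uy).
\end{gather*}
In particular $d_1\varphi_n=u\varphi_{n-1}d_1$. The first pages are free over a domain, so every cycle of $Y$ has the form $\varphi_n(y)$ for a cycle $y$ of $X$. By hypothesis $\partial(uy)=0$, and hence $\varphi_n(y)$ lifts to $Y_n$.
\end{proof}

\begin{Proposition}\label{collapse}
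$K_\cA(f_0,\dots,f_r)$ collapses.
\end{Proposition}

\begin{proof}
Put $u=t-1$ and write $f_i=ug_i$. We verify the hypothesis of Lemma~\ref{rescale}. Let $d=D(p)$, which is $1$, $p$ or $4$, and let $N=(t^d-1)/(t-1)$. Choose $j$ such that $c_j$ is a unit. By Proposition~\ref{constants}, $m_j$ is the product of $d$ and an integer prime to $p$. So $g_j$ is a unit multiple of $N$ in the local ring $\pi_0\cA$. Let $h$ consist of the remaining $g_i$. The map
\begin{gather*}
K_\cA(g)\to K_\cA(h)\otimes\cA/(N)
\end{gather*}
is an isomorphism on the second page, so we may work with its target.

If $d=1$, the target is zero. If $d=p$, then $\pi_0\cA/(N)=\mathbb{W}(k)[\zeta_p][[v]]$, and the target collapses by Lemma~\ref{regular}. If $d=4$, then $N=\Phi\Phi'$ with $\Phi=t+1$ and $\Phi'=t^2+1$, and Lemma~\ref{regular} applies to both factors. Multiplication by $\Phi$ on $\pi_*\cA/(N)$ is induced by module maps $\cA/(N)\to\cA/(\Phi')\to\cA/(N)$. Hence $\Phi y$ is a permanent cycle for every cycle $y$. By symmetry so is $\Phi'y$. Finally, $u=t\Phi-\Phi'$.
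\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{main}
Let $G$ be a compact, simple, simply-connected Lie group and $E$ an elliptic spectrum.
\begin{enumerate}
\item[$1.$] If $E$ is Landweber exact, there is an isomorphism of graded $E^0$-algebras
\begin{gather*}
\gr E^*(G)\cong H_*\Kos\big(E^0[t^{\pm1}];\ c_0(t^{m_0}-1),\dots,c_r(t^{m_r}-1)\big),
\end{gather*}
in which $H_n$ contributes to the cohomology of parity $n$.
\item[$2.$] Suppose that $2$ is not a zero divisor in $E^0$, and that the curve has no supersingular fibre of characteristic dividing $D$. Then $E^*(G)\cong\bigwedge_{E^0}P$ as rings, where
\begin{gather*}
P=\Big\{(b_i)\in(E^0)^{r+1}:\ \sum m_ic_ib_i=0\Big\}
\end{gather*}
is projective of rank $r$ and lies in odd degree.
\item[$3.$] If $E$ is a supersingular theory, there is an equivalence of $E$-modules
\begin{gather*}
E^G\simeq E^{K(\Z,3)}\big/\big(c_0(t^{m_0}-1),\dots,c_r(t^{m_r}-1)\big).
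\end{gather*}
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (3) follows from Corollary~\ref{zigzag} by passing to colimits.

For (1) we must show that the spectral sequence of Proposition~\ref{ss} collapses. Consider the finitely presented $MU_*MU$-comodules
\begin{gather*}
M_n=\ker\big(d_1\colon MU_*\gr_nF\to MU_{*-1}\gr_{n-1}F\big)\big/\operatorname{im}\big(MU_*F_n\big).
\end{gather*}
For a Landweber exact theory, collapse is equivalent to the vanishing of all $E_*\otimes_{MU_*}M_n$. By Landweber's filtration theorem \cite{La}, $M_n$ has a finite filtration whose quotients are suspensions of comodules $MU_*/(p,v_1,\dots,v_{l-1})$ with $l\geq0$. Corollary~\ref{zigzag} and Proposition~\ref{collapse} give the collapse for a supersingular theory at every prime. So only $l\ge3$ occurs. The formal group of an elliptic curve has height at most two, so these quotients vanish for every elliptic spectrum. This proves (1).

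For (2), write $f_i=(t-1)g_i$. By Proposition~\ref{constants}, the $g_i$ generate the unit ideal of $E^0[t^{\pm1}]$. So $\cK$ is the tensor product of $\Kos(E^0[t^{\pm1}];t-1)$ and the exterior algebra on the kernel of $(g_0,\dots,g_r)$. Since $g_i(1)=m_ic_i$, its homology is $\bigwedge P$. This is generated in filtration at most $1$, so the spectral sequence collapses and $E^*(G)$ is projective. The odd part of filtration $1$ is $P$. Its elements square to zero, by graded commutativity and the absence of $2$-torsion. The resulting ring homomorphism $\bigwedge P\to E^*(G)$ is an isomorphism on associated graded rings.
\end{proof}

\section{Applications and examples}\label{S5}

In this section $E$ is a supersingular theory at $p$. We begin with the analogue of Hodgkin's equivariant K\"unneth theorem. For a $G$-space $X$, let $X_\BB\to\BB G$ be the associated bundle with fibre $X$.

\begin{Theorem}\label{kunneth}
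For every finite $G$-$CW$-complex $X$ and every map $Y\to\BB G$, the natural map
\begin{gather*}
E^Y\otimes_{E^{\BB G}}E^{X_\BB}\to E^{Y\times_{\BB G}X_\BB}
\end{gather*}
is an equivalence. So there is a strongly convergent spectral sequence
\begin{gather*}
\operatorname{Tor}^{E^0[[z_0,\dots,z_r]]}_n\big(E^*(Y),E^*(X_\BB)\big)\Longrightarrow E^*\big(Y\times_{\BB G}X_\BB\big),\qquad0\le n\le r+3.
\end{gather*}
\end{Theorem}

\begin{proof}
The assertion holds for $X=G/T$ by Theorem~\ref{string} and the Leray--Hirsch theorem. By the Gysin sequence, it passes from $X$ to the circle bundle of any equivariant line bundle on $X$. It therefore holds for $G/H$ whenever $H\subset T$, since $T/H$ is a torus. By induction on cells it holds for $G\times_TX\cong G/T\times X$, for any finite $X$. By the Leray--Hirsch theorem again, the map for $G/T\times X$ is a sum of $|W|$ copies of the map for $X$. The spectral sequence is that of the tensor product, and the ground ring is regular of dimension $r+3$.
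\end{proof}

\begin{Corollary}\label{homog}\quad
\begin{enumerate}
\item[$1.$] For every closed subgroup $H\subset G$, we have $E^{G/H}\simeq E^{\BB H}/(\theta_0-c_0,\dots,\theta_r-c_r)$.
\item[$2.$] For the conjugation action of $G$ on itself,
\begin{gather*}
E^{G_\BB}\simeq E^{\BB G\times K(\Z,3)}\big/\big(\theta_0(t^{m_0}-1),\dots,\theta_r(t^{m_r}-1)\big).
\end{gather*}
\end{enumerate}
\end{Corollary}

\begin{proof}
For (1), take $Y$ to be a point and use $E\simeq E^{\BB G}/(z)$.

The proof of Theorem~\ref{kunneth} applies unchanged to $(G\times G)$-spaces over $\BB G\times\BB G$, whose cohomology is $E^0[[z,z']]$ by Lemma~\ref{LH}. Take $X=G$ with the two-sided action, and let $Y=\BB G$ be the diagonal. Then $E^Y$ is the quotient by the regular sequence $(z_i'-z_i)$. The space $X_\BB$ is $\BB G\times_{BG}\BB G\simeq\BB G\times K(\Z,3)$, and it maps to $\BB G\times\BB G$ by the projection and the action. On $\BB T$ the action sends $t$ to $t\otimes t$ and fixes the $x_j$. So it sends $\theta_i$ to $\theta_i\otimes t^{m_i}$, which gives (2).
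\end{proof}

Part (2) corresponds to the theorem of Brylinski and Zhang. In $K$-theory there is no variable $t$, the Koszul differential is zero, and one obtains $\Omega^*_{R(G)/\Z}$.

The next corollary gives a single formula for the ranks found case by case at height two (cf.~\cite{HMNS,Ni}). Let $K=E/\fm$ be the $2$-periodic Morava $K$-theory.

\begin{Corollary}
$K^*(G)$ is free over its subring $k[t]/(t-1)^{D(p)}$, with a basis consisting of the square-free monomials in $r$ odd classes. Thus $K(2)^*(G)$ has rank $D(p)\cdot2^r$, and $E^*(G)$ is free over $E^0$ if and only if $p\nmid D$.
\end{Corollary}

\begin{proof}
As in Proposition~\ref{ss}, the second page for $K\otimes F$ is the homology of $\cK\otimes_{E^0} k$. By Proposition~\ref{constants}, this is an exterior algebra on $r$ generators over $k[t]/(t^{D(p)}-1)$. It is generated in filtration at most $1$, so the spectral sequence collapses. The module $E^*(G)$ has generic rank $2^r$, and it is free exactly when $K^*(G)$ has the same dimension.
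\end{proof}

\begin{Example}
Let $G=\operatorname{Spin}(2n)$ with $n\ge4$, and let $p=2$. Four of the comarks are $1$ and the other $n-3$ are $2$. So $\cK$ is determined by the ideal $J=(c_i:m_i=1)$, which we now compute.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard weights. By Lemma~\ref{good}(3), we have $L\cong\bigotimes_j\epsilon_j^*\cO_C(0)$. Let $\theta$ be the canonical section of this bundle. The module $H^0(A,L)$ has rank four, so all of it is invariant, and $J$ is the image of evaluation at the origin. The theta group of $L$ acts irreducibly on $H^0(A_k,L)$ \cite[Chapter~V]{MB}. By Nakayama's lemma, $H^0(A,L)$ is generated by the coefficients of the universal translate of $\theta$. So $J$ is the smallest ideal modulo which $\theta$ vanishes on the kernel of the polarization. The map $(\epsilon_1,\dots,\epsilon_n)$ sends this kernel faithfully flatly onto the diagonal copy of $C[2]$ in $C^n$. Therefore $J$ is generated by the coefficients of $x^n$ in the free $E^0$-module $\cO(C[2])$, for any coordinate $x$.

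As in \cite{Re2}, take the curve $Y^2+vXY+Y=X^3$ and the coordinate $x=X/Y$. Then $C[2]$ is defined by $x(x^3-vx-2)=0$. Write
\begin{gather*}
x^{n-1}\equiv b_0+b_1x+b_2x^2\pmod{x^3-vx-2}.
\end{gather*}
Then $J=(b_0,b_1,b_2)$, and Theorem~\ref{main} gives
\begin{gather*}
\gr E^*(\operatorname{Spin}(2n))\cong H_*\Kos\Big(\frac{E^0[t]}{(t^2-1)};\ (t-1)b_0,\,(t-1)b_1,\,(t-1)b_2\Big)\otimes{\textstyle\bigwedge}(y_1,\dots,y_{n-3}).
\end{gather*}
In particular, $J$ is the annihilator in $E^0$ of $t-1\in E^0(\operatorname{Spin}(2n))$. The first values are as follows.
\begin{center}
\begin{tabular}{c|cccc}
$2n$ & $8$, $10$ & $12$ & $14$ & $16$\\ \hline
$J$ & $(2,v)$ & $(2,v^2)$ & $(4,v^2)$ & $(4v,\ 2v^2,\ 4+v^3)$
\end{tabular}
\end{center}
\end{Example}

\begin{Example}
Let $G=G_2$ and $p=2$. The comarks are $1,1,2$, and the ideal $J$ of level one theta constants lies in $\fm$ by Proposition~\ref{constants}. The inclusion $G_2\subset\operatorname{Spin}(8)$ preserves $q$, so the previous example gives $J=\fm$. The Koszul complex reduces to that of $2(t-1)$ and $v(t-1)$ over $E^0[t]/(t^2-1)$. Its homology modules are $H_0=E^0\oplus k$, $H_1=E^0\oplus\fm$ and $H_2=E^0$. Hence
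\begin{gather*}
E^0(G_2)\cong E^0\oplus E^0\oplus k,\qquad E^1(G_2)\cong E^0\oplus\fm,
\end{gather*}
in agreement with Yagita's computation of $BP^*(G_2)$ \cite{Ya}.
\end{Example}

\end{document}
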